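\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Montgomery's conjecture below $3/4$]{Montgomery's Large Values Conjecture below the Exponent $3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M06, 11L40; Secondary 11N35, 42B20.}
\keywords{Large value estimates; Montgomery's conjecture; Dirichlet characters; Furstenberg estimates.}

\begin{abstract}
It is shown that a Dirichlet polynomial of length $N$ with $1$-bounded coefficients has size at least $N^{\sigma}$ at only $O(N^{2-2\sigma}\log N)$ well-spaced points of $[-T,T]$, provided that $\sigma\geq 0.746$ and $T\leq N^{1+c}$, where $c>0$ is absolute. This is the bound conjectured by Montgomery. The Hal\'asz--Montgomery method reaches it only for $\sigma>3/4$, even on the Lindel\"of hypothesis.

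The theorem allows twists by all primitive characters of conductor at most $N^{c}$. We also show that the extension of the conjecture to varying moduli is false. It fails for every $1/2<\sigma<3/4$, and for $1/2<\sigma\leq 5/8$ it fails even when the conductors are bounded by an arbitrarily small power of $N$.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to study Montgomery's large values conjecture for Dirichlet polynomials of length $N$ at values smaller than $N^{3/4}$. Throughout,
\[
D(t,\chi)=\sum_{N<n\leq 2N}a_n\chi(n)n^{it},\qquad |a_n|\leq 1 .
\]
A set $W$ of pairs $(t,\chi)$ is called \emph{$(Q,T)$-spaced} if each $\chi$ is a primitive character of conductor at most $Q$, each $t$ lies in $[-T,T]$, and distinct pairs with the same character satisfy $|t-t'|\geq1$. The case $Q=1$ is that of ordinary Dirichlet polynomials. Our main result is the following.

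\begin{theorem}[Montgomery's bound below $3/4$]\label{main}
There is an absolute constant $c>0$ with the following property. Let $N\geq2$, $\sigma\geq0.746$, $Q\leq N^{c}$ and $T\leq N^{1+c}$. If $W$ is $(Q,T)$-spaced and $|D(t,\chi)|\geq N^{\sigma}$ for all $(t,\chi)\in W$, then
\[
|W|\ll N^{2-2\sigma}\log N .
\]
\end{theorem}

Montgomery's conjecture \cite[p.~142]{M2} asserts that, for $Q=1$, $T\leq N^{O(1)}$ and any fixed $\sigma>1/2$,
\begin{equation}\label{conj}
|W|\leq N^{2-2\sigma+o(1)} .
\end{equation}
The exponent cannot be lowered. The conjecture implies the density hypothesis and, as Bourgain \cite{B} showed, the Kakeya conjecture. We refer to \cite{G} for a survey.

To place Theorem \ref{main}, we recall the known estimates. The mean value theorem and the large sieve \cite[Chapter 7]{M1} give
\begin{equation}\label{mvt}
|W|\leq N^{o(1)}\big(N^{2-2\sigma}+Q^2TN^{1-2\sigma}\big),
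\end{equation}
which is \eqref{conj} when $Q^2T\leq N$. The method of Hal\'asz, Tur\'an and Montgomery \cite{HT,M1} gives \eqref{conj} in certain ranges with $\sigma>3/4$. On the Lindel\"of hypothesis for Dirichlet $L$-functions it gives \eqref{conj} for all $\sigma>3/4$ and all $Q,T\leq N^{O(1)}$. Guth and Maynard \cite{GM} were the first to improve on \eqref{mvt} for some $\sigma\leq 3/4$, and Chen, Gupta and Li \cite{CGL} refined their argument and extended it to a fixed modulus. For $Q=1$, $N\geq T^{2/3}$ and $0.7\leq\sigma\leq0.8$, the outcome \cite[Proposition 3.1]{CGL} is
\[
|W|\leq N^{o(1)}\big(N^{2-2\sigma}+T^{1/2}N^{3-4\sigma}+T^{4/3}N^{2-4\sigma}\big).
\]
Here the second term exceeds the first whenever $\sigma\leq3/4$ and $T>N$. To our knowledge, \eqref{conj} was not previously known, even on the Lindel\"of hypothesis, for any $\sigma\leq3/4$ and $T=N^{\tau}$ with $\tau>1$. Bourgain's example \cite{B} of coefficients supported on a short interval shows that, for $\sigma<3/4$, Theorem \ref{main} becomes false if $|a_n|\leq1$ is weakened to $\sum|a_n|^2\leq N$.

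A proof of the Riemann hypothesis for Dirichlet $L$-functions has recently been announced \cite{A}. It would supersede the zero density estimates of \cite{GM,CGL} and would settle \eqref{conj} for $\sigma>3/4$; see \cite{P} for a related consequence. The range $\sigma\leq3/4$ is then what remains of the large values problem. We make no use of \cite{A}.

Cutting $[-T,T]$ into intervals of length $N^{1+c}$, we obtain a power saving over the second term of \eqref{mvt} for every $T$.

\begin{corollary}
If the condition $T\leq N^{1+c}$ is dropped from Theorem \ref{main}, then
\[
|W|\ll \big(N^{2-2\sigma}+TN^{1-2\sigma-c}\big)\log N .
\]
\end{corollary}

The classical large value estimates hold for $(Q,T)$-spaced sets with $Q^2T$ in place of $T$. One might therefore expect \eqref{conj} to hold for all $Q,T\leq N^{O(1)}$. Our second result shows that it does not.

\begin{theorem}[Counterexamples for varying moduli]\label{counter}\
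\begin{enumerate}
\item[(a)] Fix $1/2<\sigma<3/4$. For every large $N$ there is a real $\alpha$ such that, with $a_n=e(-\alpha n)$, we have $|D(0,\chi)|\geq N^{\sigma}$ for $\gg N^{5-6\sigma}/\log N$ primitive characters $\chi$ of conductor at most $N^{2-2\sigma}$.
\item[(b)] Fix an integer $d\geq1$ and $\frac12<\sigma<\frac58+\frac1{16d+8}$. There is a $\kappa>0$ such that, for infinitely many $N$, there are coefficients with $|a_n|=1$ and an $(N^{1/(4d+1)},N)$-spaced set $W$ satisfying
\[
|W|\geq N^{2-2\sigma+\kappa},\qquad |D(t,\chi)|\geq N^{\sigma}\quad\text{for all }(t,\chi)\in W .
\]
\end{enumerate}
\end{theorem}

Note that $5-6\sigma>2-2\sigma$ precisely when $\sigma<3/4$. Part (a), whose proof is very short, also shows that \eqref{mvt} is sharp at $Q=N^{2-2\sigma}$, $T=1$.

Let $\sigma^*(\theta)$ be the infimum of those $\sigma_0$ such that \eqref{conj} holds for all $\sigma\geq\sigma_0$, $Q\leq N^{\theta}$ and $T\leq N^{1+\theta}$. The two theorems show that this threshold depends on $\theta$.

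\begin{corollary}
For $0<\theta\leq c$ we have $5/8<\sigma^*(\theta)\leq0.746$. For $\theta>1/2$ we have $\sigma^*(\theta)\geq3/4$, with equality on the Lindel\"of hypothesis for Dirichlet $L$-functions.
\end{corollary}

The mean value form of Montgomery's conjecture fails for varying moduli as well. With $Q=N^{p/4}$ it would bound the sum below by $N^{p+o(1)}$, which is correct for $p=2$ and $p=4$. Taking $\sigma=1-p/8$ in Theorem \ref{counter}(a) gives the following.

\begin{corollary}
Fix $2<p<4$. For every large $N$ there are coefficients with $|a_n|=1$ such that
\[
\sum_{q\leq N^{p/4}}\ \sum_{\substack{\chi\bmod q\\ \chi\ \mathrm{primitive}}}|D(0,\chi)|^p\gg \frac{N^{p+(p-2)(4-p)/8}}{\log N}.
\]
\end{corollary}

We do not settle the original conjecture. The constant $c$ is small, and Theorem \ref{counter} says nothing about $Q=1$ or about a single fixed modulus.

\subsection{Notation and Conventions}
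The symbols $\ll$, $O(\cdot)$ and $\asymp$ have their usual meanings. In Sections \ref{sec:sep} and \ref{sec:proof}, $A\lessapprox B$ means that $A\ll_\epsilon U^{\epsilon}B$ for every $\epsilon>0$; in Section \ref{sec:energy} it means the same with $\delta^{-1}$ in place of $U$. The parameters $N$, $U$ and $\delta^{-1}$ may always be assumed large. We use $|\cdot|$ for the cardinality of a finite set, the length of an interval and the area of a planar set. We put $e(x)=e^{2\pi ix}$, $\hat f(\xi)=\int f(x)e(-\xi x)\,dx$ and
\[
\varphi(u)=u\log u .
\]
We fix a smooth function $w\geq0$ supported on $[1/2,3]$ and equal to $1$ on $[1,2]$. We also fix a Schwartz function $\eta$ with $|\eta|\geq1$ on $[0,1]$ and with $\hat\eta$ supported on $[-1,1]$.

\section{Sketch outline}

For this sketch take $Q=1$ and $\sigma=3/4$, and ignore factors $N^{O(c)}$. Suppose that $|W|$ is a little larger than $N^{1/2}$. By duality and Poisson summation, a bilinear form
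\begin{equation}\label{sketch}
\sum_{\substack{t,s\in W\\ t-s\asymp N}}\alpha_t\beta_s\,e^{i\varphi(t-s)},\qquad |\alpha_t|,|\beta_s|\leq1,
\end{equation}
must then have size about $|W|^2$. Both the trivial bound and the $L^2$ bound just allow this. It really does happen when $W$ is a union of a few intervals of length $N^{1/2}$, and this is Bourgain's example. We obtain a power saving in three steps.

First, we use $|a_n|\leq1$. If many points of $W$ lie in intervals of length $\rho$, we cut $D$ into $\rho$ pieces which are orthogonal on each such interval. Boundedness prevents the coefficients from concentrating on a few pieces, so we may average the Hal\'asz inequality over all of them. It follows that, after discarding half of $W$, an interval of length $\rho\geq N^{1/2}$ contains at most about $\rho^{1/2}$ points.

Let $\nu$ be the number of points of $W$ in a typical occupied interval of length $N^{1/2}$. The second step treats small $\nu$. We cut \eqref{sketch} into blocks of side $N^{3/4}$ and sum the fourth powers of their Schatten $4$-norms. This produces a bilinear form in pairs $(t,t+h)$ and $(s,s+k)$ with phase close to $-hk/(t-s)$. The mixed Hessian of this phase is nondegenerate, and we win when $\nu<N^{1/8}$.

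The third step treats large $\nu$. On an interval of length $N^{1/2}$ around $s_0$, the sum over $t$ is a trigonometric polynomial with frequencies $\log(t-s_0)$. Its fourth moment is controlled by the multiplicative energy of $W-s_0$. By the first step and the two-ends Furstenberg inequality of Wang and Wu \cite{WW1,WW2}, this energy cannot be nearly maximal for most $s_0\in W$. We gain a power of $\nu$.

The bound for \eqref{sketch} is a kind of fractal uncertainty principle. The use of additive energy for such bounds goes back to Dyatlov and Zahl \cite{DZ}. The closest work is that of Cohen and Dyatlov \cite{CD}, who prove an uncertainty principle for nonlinear phases through an energy bound coming from projection theory, and who mention a companion argument based on a two-ends Furstenberg theorem. Our third step is of the same type. We give a direct proof because we need polynomial dependence on the non-concentration constant. The second step rests on H\"ormander's $L^2$ argument \cite{H}.

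The counterexamples start from the observation that $e(\alpha n)$ correlates with every nonprincipal character modulo a prime $q$ as soon as $\alpha$ is close to a fraction $b/q$, and that one $\alpha$ can be close to many fractions. For small moduli we combine this with Bourgain's passage \cite{B} from Kakeya configurations to Dirichlet polynomials, applied to a grid whose projections in the directions $1/q$ are small.

\section{Reduction to main proposition}

Theorem \ref{main} will be deduced from the following bilinear estimate.

\begin{proposition}\label{bilinear}
Let $U\geq2$ and $K\geq1$. Let $X,Y\subset\R$ be $1$-separated sets, each contained in an interval of length $U/100$, such that
\begin{equation}\label{position}
U/4\leq t-s\leq4U\qquad(t\in X,\ s\in Y).
\end{equation}
Suppose that $|X\cap I|,|Y\cap I|\leq K|I|^{1/2}$ for every interval $I$ with $|I|\geq U^{1/2}$. Then, for $|\alpha_t|,|\beta_s|\leq1$,
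\[
\mathcal B:=\sum_{t\in X}\sum_{s\in Y}\alpha_t\beta_s\,e^{i\varphi(t-s)}\ll_\epsilon K^{16/9}U^{143/144+\epsilon}.
\]
\end{proposition}

The trivial bound is $K^2U$. We begin with two standard facts.

\begin{lemma}[Sampling]\label{sampling}
Let $F(t)=\sum_jb_je^{i\lambda_jt}$ be a finite sum whose frequencies $\lambda_j$ lie in an interval of length $O(1)$. If $\rho\geq1$ and $\mathcal T\subset[\tau,\tau+\rho]$ is $1$-separated, then
\[
\sum_{t\in\mathcal T}|F(t)|^2\ll\rho\int_{\R}|\eta(y)|^2|F(\tau+\rho y)|^2\,dy .
\]
When the square on the right is expanded, only pairs with $|\lambda_j-\lambda_{j'}|\leq4\pi/\rho$ contribute.
\end{lemma}

\begin{proof}
We may assume that $\lambda_j=O(1)$. The function $g(t)=\eta((t-\tau)/\rho)F(t)$ then has Fourier support in a bounded interval, so $\sum_{\mathcal T}|g(t)|^2\ll\|g\|_2^2+\|g'\|_2^2\ll\|g\|_2^2$. The last assertion holds because $|\eta|^2$ has Fourier support in $[-2,2]$.
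\end{proof}

Next, let $\chi,\chi'$ be primitive with conductors $q,q'$, and let $g$ be smooth and compactly supported. Poisson summation gives
\begin{equation}\label{poisson}
\sum_{n}\chi(n)\overline{\chi'}(n)g(n)=\sum_{\gamma\in(qq')^{-1}\Z}\kappa_{\chi,\chi'}(\gamma)\hat g(\gamma),
\end{equation}
where $\kappa_{\chi,\chi'}(\gamma)$ is the mean value of $\chi(n)\overline{\chi'}(n)e(\gamma n)$. Thus $|\kappa_{\chi,\chi'}(\gamma)|\leq1$, and $\kappa_{\chi,\chi'}(0)=0$ unless $\chi=\chi'$.

For the rest of this section $\Lambda=N^c$, and $W$ is a $(\Lambda,\Lambda N)$-spaced set. The exponents in expressions $\Lambda^{O(1)}$ do not depend on $c$. The next lemma is the only place where we need a pointwise bound on the coefficients.

\begin{lemma}[Large values in clusters]\label{cluster}
Let $N^{1/2}\leq\rho\leq N$. Let $\Omega$ be a set of pairs $(\tau,\chi)$ with $\tau\in\rho\Z$, $|\tau|\leq2\Lambda N$ and $\chi$ primitive of conductor at most $\Lambda$. Let $W(\Omega)$ be the set of $(t,\chi)\in W$ such that $t\in[\tau,\tau+\rho)$ for some $(\tau,\chi)\in\Omega$. Then, for an absolute constant $C$,
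\[
\sum_{(t,\chi)\in W(\Omega)}|D(t,\chi)|^2\ll N^2+\Lambda^{C}N^{3/2}\rho^{1/2}|\Omega| .
\]
\end{lemma}

\begin{proof}
Put $H=N/\rho\in[1,N^{1/2}]$ and $x_j=N+jH$ for $0\leq j<\rho$. Write $D=\sum_jD_j$, where $D_j$ consists of the terms with $x_j<n\leq x_j+H$. The frequencies of $D_j$ come within $4\pi/\rho$ of those of only $O(1)$ other pieces. By Lemma \ref{sampling}, the sum to be estimated is
\[
\ll\rho\int_{\R}|\eta(y)|^2\sum_j\sum_{(\tau,\chi)\in\Omega}|D_j(\tau+\rho y,\chi)|^2\,dy .
\]
Let $g_{j,u}(x)=w(1+(x-x_j)/H)x^{iu}$, and let $G_j$ be the $\Omega\times\Omega$ matrix with entries $\sum_n\chi(n)\overline{\chi'}(n)g_{j,\tau-\tau'}(n)$. The coefficients $a_nn^{i\rho y}$ in the $j$th piece have squared $\ell^2$ norm $O(H)$. By duality the sum over $\Omega$ is $O(H\|G_j\|)$. It therefore suffices to prove that
\begin{equation}\label{gram}
\sum_j\|G_j\|\ll N+\Lambda^{O(1)}(N\rho)^{1/2}|\Omega| .
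\end{equation}

Apply \eqref{poisson} and write $G_j=G_j^0+G_j^1$, where $G_j^0$ comes from $\gamma=0$. Integration by parts gives $\hat g_{j,u}(0)\ll H(1+|u|/\rho)^{-2}$. Hence $\|G_j^0\|\ll H$ by Schur's test, and these terms contribute $O(N)$ to \eqref{gram}.

Now let $\gamma\neq0$, so that $|\gamma|\geq\Lambda^{-2}$, and let $|u|\leq4\Lambda N$. Substitute $x=x_j+Hy$. The nonlinear part of $u\log x$ has derivatives in $y$ of size $O(|u|H^2/N^2)=O(\Lambda)$, and so
\[
\hat g_{j,u}(\gamma)\ll H\Big(1+\frac H\Lambda\Big|\frac u{x_j}-2\pi\gamma\Big|\Big)^{-2}.
\]
For $|\gamma|>\Lambda^2$ this is $O(\Lambda^2\gamma^{-2})$, so these $\gamma$ contribute $O(\Lambda^{O(1)})$ to each entry. For each of the $O(\Lambda^4)$ remaining $\gamma$ we have $|u/x_j-2\pi\gamma|\gg|x_j-x^*|/(\Lambda^2N)$, where $x^*=u/(2\pi\gamma)$. Consequently
\[
\sum_j|\hat g_{j,u}(\gamma)|^2\ll H^2\Big(1+\frac{\Lambda^3N}{H^2}\Big)\ll\Lambda^3N .
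\]
The Hilbert--Schmidt norms thus satisfy $\sum_j\|G_j^1\|_{HS}^2\ll\Lambda^{O(1)}N|\Omega|^2$, and \eqref{gram} follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{bilinear}]
Put
\[
K_0=N^{3/2-2\sigma}\leq N^{1/125},\qquad K_1=\Lambda^{C+1}\max(1,K_0).
\]
For each $\rho=2^kN^{1/2}\leq N$ with $k\geq0$, let $\Omega_\rho$ be the set of $(\tau,\chi)$ with $\tau\in\rho\Z$ for which $[\tau,\tau+\rho)\times\{\chi\}$ contains more than $K_1\rho^{1/2}$ elements of $W$. Then $|\Omega_\rho|\leq|W|/(K_1\rho^{1/2})$, and Lemma \ref{cluster} gives
\[
|W(\Omega_\rho)|\ll N^{2-2\sigma}+|W|/\Lambda .
\]
Let $W'$ be what remains of $W$ after all the sets $W(\Omega_\rho)$ are removed. Then $|W|\ll|W'|+N^{2-2\sigma}\log N$, so it suffices to show that $|W'|\ll N^{2-2\sigma}$. Write $W'_\chi=\{t:(t,\chi)\in W'\}$. As this set lies in $[-\Lambda N,\Lambda N]$, the construction gives
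\begin{equation}\label{frostman}
|W'_\chi\cap I|\ll\Lambda K_1|I|^{1/2}\qquad\text{whenever }|I|\geq N^{1/2}/\Lambda .
\end{equation}

Choose unimodular $c_{t,\chi}$ with $c_{t,\chi}D(t,\chi)=|D(t,\chi)|$. By Cauchy--Schwarz and \eqref{poisson},
\begin{align}
|W'|^2N^{2\sigma}&\ll N\sum_nw\Big(\frac nN\Big)\Big|\sum_{(t,\chi)\in W'}c_{t,\chi}\chi(n)n^{it}\Big|^2\notag\\
&=N\sum_{\chi,\chi'}\sum_\gamma\kappa_{\chi,\chi'}(\gamma)\sum_{t\in W'_\chi}\sum_{s\in W'_{\chi'}}c_{t,\chi}\overline{c_{s,\chi'}}\,I_\gamma(t-s),\label{halasz}
\end{align}
where $I_\gamma(u)=\int w(x/N)x^{iu}e(-\gamma x)\,dx$. Since $I_0(u)\ll N(1+|u|)^{-2}$, the terms with $\gamma=0$ contribute $O(N^2|W'|)$. For $|\gamma|>\Lambda^2$ we have $I_\gamma(t-s)\ll N(N|\gamma|)^{-10}$, which is negligible.

There remain $O(\Lambda^{O(1)})$ triples $(\chi,\chi',\gamma)$, each with $\Lambda^{-2}\leq|\gamma|\leq\Lambda^2$. Fix one of them. As $I_{-\gamma}(u)=\overline{I_\gamma(-u)}$, we may suppose that $\gamma>0$. Put $U=2\pi\gamma N$. Stationary phase gives, uniformly in $u$,
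\[
I_\gamma(u)=\frac N{U^{1/2}}\,w_1\Big(\frac uU\Big)\Big(\frac N{eU}\Big)^{iu}e^{i\varphi(u)}+O(NU^{-3/2}),
\]
where $w_1(v)=e^{-i\pi/4}(2\pi v)^{1/2}w(v)$. The main term is understood to vanish unless $U/2\leq u\leq3U$.

Cut $[-\Lambda N,\Lambda N]$ into $O(\Lambda^3)$ intervals of length $U/100$. Any pair of intervals on which the main term does not vanish identically satisfies \eqref{position}. We separate the variables in $w_1((t-s)/U)$ by Fourier inversion. By \eqref{frostman}, Proposition \ref{bilinear} applies to the resulting forms with $K\ll\Lambda K_1$, and we take $\epsilon=c$. Each form is also trivially at most $|W'|^2$. Dividing \eqref{halasz} by $N^{2\sigma}$, we arrive at
\[
|W'|^2\ll N^{2-2\sigma}|W'|+\Lambda^{O(1)}K_0\min\big(|W'|^2,\,K_1^{16/9}N^{143/144}\big)+\Lambda^{O(1)}K_0N^{-1}|W'|^2 .
\]
If $c$ is small, the last term can be absorbed on the left. So can the middle term when $K_0\leq N^{-1/250}$. Otherwise $N^{-1/250}\leq K_0\leq N^{1/125}$. Since $K_0^2N=N^{4-4\sigma}$, the middle term is then at most
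\[
N^{4-4\sigma}\Lambda^{O(1)}\max\big(K_0^{-1},K_0^{7/9}\big)N^{-1/144}\leq N^{4-4\sigma}\Lambda^{O(1)}N^{7/1125-1/144}.
\]
As $7/1125<1/144$, this is at most $N^{4-4\sigma}$ for a sufficiently small absolute $c$. In all cases $|W'|\ll N^{2-2\sigma}$.
\end{proof}

\section{The contribution of well-separated sets}\label{sec:sep}

We first bound $\mathcal B$ when the points are far apart.

\begin{lemma}\label{separated}
Let $X,Y$ be $U^{1/2}$-separated sets, each contained in an interval of length $U/100$, and satisfying \eqref{position}. Then, for $|\alpha_t|,|\beta_s|\leq1$,
\[
|\mathcal B|\lessapprox U^{3/16}(|X||Y|)^{3/4}.
\]
\end{lemma}

\begin{proof}
After a common translation we may assume that $X,Y\subset[-5U,5U]$. Partition $\R$ into intervals of length $U^{3/4}$, which we call windows. Splitting $X$ and $Y$ into $O(\log U)$ subsets, we may assume that $X$ meets $J_1$ windows, each in $\asymp k_1$ points, and that $Y$ meets $J_2$ windows, each in $\asymp k_2$ points. Thus
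\begin{equation}\label{windows}
J_1,J_2\ll U^{1/4},\qquad J_1k_1\asymp|X|\ll U^{1/2},\qquad J_2k_2\asymp|Y|\ll U^{1/2}.
\end{equation}
For a pair of windows, let $M$ be the corresponding block of the matrix $(e^{i\varphi(t-s)})$. Its contribution to $\mathcal B$ is $\ll(k_1k_2)^{1/2}\|M\|$, and $\|M\|^4\leq\operatorname{tr}((MM^*)^2)$. H\"older's inequality gives
\begin{equation}\label{holder}
|\mathcal B|^4\ll(J_1J_2)^3(k_1k_2)^2S\asymp J_1J_2|X|^2|Y|^2S,\qquad S=\sum_{t,t'}\sum_{s,s'}e^{i\Phi}.
\end{equation}
Here $t,t'\in X$ lie in a common window, so do $s,s'\in Y$, and
\[
\Phi=\varphi(t-s)-\varphi(t'-s)-\varphi(t-s')+\varphi(t'-s').
\]
The terms with $t=t'$ or $s=s'$ contribute $O(|X||Y|(k_1+k_2))$ to $S$.

Divide the other terms into $O(\log^2U)$ ranges $H_1\leq|t'-t|<2H_1$, $H_2\leq|s'-s|<2H_2$, where $U^{1/2}\leq H_1,H_2\leq U^{3/4}$. Fix one range, put $Z=H_1H_2/U\in[1,U^{1/2}]$, and let $\mathcal X$ and $\mathcal Y$ be the sets of points
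\[
x=\Big(\frac tU,\frac{t'-t}{H_1}\Big),\qquad y=\Big(\frac sU,\frac{s'-s}{H_2}\Big).
\]
Then $|\mathcal X|\ll|X|k_1$ and $|\mathcal Y|\ll|Y|k_2$. A square of side $1/Z$ contains $O(\mu)$ points of $\mathcal X$, where $\mu=U^{1/2}/Z\geq1$. Indeed, $t$ is confined to an interval of length $U/Z$, and then $t'$ is confined to an interval of length $H_1/Z\leq U^{1/2}$. The same holds for $\mathcal Y$.

Since $\varphi''(u)=1/u$, we have $\Phi=Z\Psi(x,y)$ with
\[
\Psi(x,y)=-x_2y_2\int_0^1\!\!\int_0^1\frac{da\,db}{x_1-y_1+aH_1x_2/U-bH_2y_2/U}.
\]
On a fixed neighbourhood of the relevant region, $\Psi$ differs from $\Psi_0=-x_2y_2/(x_1-y_1)$ by $O_k(U^{-1/4})$ in each $C^k$ norm. A calculation gives
\[
\det\Big(\frac{\partial^2\Psi_0}{\partial x_i\partial y_j}\Big)=-\frac{x_2y_2}{(x_1-y_1)^4},
\]
which is bounded away from $0$. Splitting $\mathcal X$ and $\mathcal Y$ into $O(1)$ pieces, we may therefore assume that each lies in a small square, and that
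\begin{equation}\label{gradient}
|\nabla_y\Psi(x,y)-\nabla_y\Psi(x',y)|\gg|x-x'|
\end{equation}
for $x,x'\in\mathcal X$ and $y\in\operatorname{supp}\omega$. Here $\omega\geq0$ is a fixed smooth bump equal to $1$ on the double of the square containing $\mathcal Y$.

Let $F(y)=\sum_{x\in\mathcal X}e^{iZ\Psi(x,y)}$. Sobolev's inequality on squares of side $\asymp1/Z$ gives
\[
\sum_{y\in\mathcal Y}|F(y)|^2\ll\mu Z^2\sum_{|\mathbf a|\leq2}\int\omega(y)\big|Z^{-|\mathbf a|}\partial^{\mathbf a}F(y)\big|^2\,dy .
\]
Each $Z^{-|\mathbf a|}\partial^{\mathbf a}F$ has the form $\sum_xb(x,y)e^{iZ\Psi(x,y)}$, where $b$ has bounded derivatives. We expand the square and integrate by parts using \eqref{gradient}. Each integral is then
\[
\ll\sum_{x,x'\in\mathcal X}(1+Z|x-x'|)^{-3}\ll\mu|\mathcal X| .
\]
Hence $\sum_{y\in\mathcal Y}|F(y)|\ll\mu Z(|\mathcal X||\mathcal Y|)^{1/2}$. As $\mu Z=U^{1/2}$, we have shown that
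\[
S\lessapprox|X||Y|(k_1+k_2)+U^{1/2}(|X||Y|k_1k_2)^{1/2}.
\]
By \eqref{windows}, $J_1J_2S\lessapprox U^{3/4}|X||Y|$. Inserting this into \eqref{holder} completes the proof.
\end{proof}

\section{Energy bound}\label{sec:energy}

In this section we bound the multiplicative energy of the translates of a non-concentrated set. The input is the following incidence theorem, which builds on the Furstenberg set estimate of Ren and Wang \cite{RW}. It is \cite[Theorem 2.1]{WW1}, in the form given by the case $t=1$ of the main theorem of \cite{WW2}, after rescaling by a constant.

\begin{theorem}[Wang--Wu]\label{WW}
Let $0<\epsilon_2<\epsilon_1<1$, $\epsilon>0$ and $C\geq1$. Let $\mathcal L$ be a set of lines $y=ax+b$ whose parameters $(a,b)$ are $\delta$-separated, lie in $[-C,C]^2$, and number at most $Cr/\delta$ in any disc of radius $r\in[\delta,1]$. For each $\ell\in\mathcal L$ let $Y(\ell)$ be a union of $\delta$-discs centred on $\ell\cap[-C,C]^2$, with $|Y(\ell)|\geq\lambda\delta$. Suppose that the $\delta$-neighbourhood of any segment of $\ell$ of length $\delta^{\epsilon_1}$ meets $Y(\ell)$ in area at most $C\delta^{\epsilon_2}|Y(\ell)|$. Then
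\[
\Big|\bigcup_{\ell\in\mathcal L}Y(\ell)\Big|\gg_{\epsilon,\epsilon_1,\epsilon_2,C}\delta^{\epsilon+\epsilon_1/2}\lambda^{1/2}\sum_{\ell\in\mathcal L}|Y(\ell)| .
\]
\end{theorem}

\begin{proposition}\label{energy}
Let $m_1\geq m_2\geq\delta^{-1/2}$. Let $A,B\subset[-5,5]$ be $\delta$-separated sets with $1/5\leq a-s\leq5$ for all $a\in A$, $s\in B$. Suppose that
\[
|A\cap I|\leq m_1|I|^{1/2},\qquad|B\cap I|\leq m_2|I|^{1/2}
\]
for all intervals $I$ with $|I|\geq\delta$. For a fixed constant $C_0$, let $E(A,B)$ be the number of $(s,a_1,a_2,a_3,a_4)\in B\times A^4$ with
\[
\Big|\log\frac{(a_1-s)(a_2-s)}{(a_3-s)(a_4-s)}\Big|\leq C_0\delta .
\]
Then
\[
E(A,B)\lessapprox m_1^3m_2\,\Gamma^{1/2},\qquad\text{where }\ \Gamma=(\delta m_1^2/m_2)^{1/2}.
\]
\end{proposition}

\begin{proof}
Trivially $E(A,B)\ll m_1^3m_2$, so we may assume that $\Gamma\leq1$. The hypotheses give $\Gamma\geq\delta^{1/4}$. For $p=(a,b)\in A^2$ and $s\in B$ put
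\[
f_s(p)=\frac{a-b}{b-s}=\frac{a-s}{b-s}-1 .
\]
For $P\subset A^2$ and $z\in\delta\Z$, let $r_P(s,z)$ be the number of $p\in P$ with $z\leq f_s(p)<z+\delta$. Since $s,z,b$ leave $O(1)$ choices for $a$, we have
\begin{equation}\label{trivialr}
r_P(s,z)\ll m_1,\qquad\sum_{s,z}r_P(s,z)\ll|P|m_2 .
\end{equation}
A tuple counted by $E(A,B)$ has $f_s(a_1,a_3)-f_s(a_4,a_2)\ll\delta$. Hence $E(A,B)\ll\sum_{s,z}r_{A^2}(s,z)^2$. Partition $A^2$ into the set where $|a-b|\leq\Gamma$ and $O(\log\delta^{-1})$ sets where $\Delta<|a-b|\leq2\Delta$, with $\Gamma\leq\Delta\ll1$. It suffices to show for each part $P$ that
\begin{equation}\label{goal}
\sum_{s,z}r_P(s,z)^2\lessapprox m_1^3m_2\Gamma^{1/2}.
\end{equation}
The first part has $O(m_1^2\Gamma^{1/2})$ elements, so \eqref{goal} follows for it from \eqref{trivialr}.

Now let $P$ be the part attached to $\Delta$, so that $|P|\ll m_1^2\Delta^{1/2}$. By dyadic pigeonholing there are a number $r\ll m_1$ and a set $\mathcal S$ of pairs $(s,z)$, each with $r_P(s,z)\asymp r$, such that the left side of \eqref{goal} is $\lessapprox r^2|\mathcal S|$. For $p\in P$ let
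\[
B_p=\big\{s\in B:\ (s,\delta\lfloor f_s(p)/\delta\rfloor)\in\mathcal S\big\}.
\]
Then $\sum_p|B_p|\asymp r|\mathcal S|$. Pigeonholing again, we find $\theta\ll1$ and $P'\subset P$ with
\begin{equation}\label{pigeon}
|B_p|\asymp\theta m_2\quad(p\in P'),\qquad r|\mathcal S|\lessapprox\theta m_2|P'| .
\end{equation}
In particular $r^2|\mathcal S|\lessapprox r\theta\Delta^{1/2}m_1^2m_2$. If $\theta^2\Delta\leq\Gamma$, this proves \eqref{goal}. So assume that $\theta^2\Delta>\Gamma$. We claim that
\begin{equation}\label{claim}
r\lessapprox\frac{m_1\Gamma}{\Delta\theta^{3/2}} .
\end{equation}
This will finish the proof, as it gives
\[
r\theta\Delta^{1/2}\lessapprox m_1\Gamma(\theta\Delta)^{-1/2}\ll m_1\Gamma(\theta^2\Delta)^{-1/2}\leq m_1\Gamma^{1/2}.
\]

To prove \eqref{claim}, attach to $p=(a,b)\in P'$ the line
\[
\ell_p:\quad y=\frac{\Delta(b-x)}{a-b}.
\]
Its slope has absolute value in $[1/2,1)$ and its intercept is $O(1)$. If the parameters of $\ell_p$ lie in a given square of side $\rho\geq\delta$, then $a$ and $b$ are each confined to an interval of length $O(\rho)$. Such a square therefore contains the parameters of $O(m_1^2\rho)$ of the lines.

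Choose a maximal subset of $P'$ such that, for each $k\geq0$, every square of the grid $2^k\delta\Z^2$ contains at most $2^k$ of the corresponding parameters. Call a square saturated if it contains exactly $2^k$. By maximality every parameter arising from $P'$ lies in a saturated square, and the maximal saturated squares are disjoint. The subset thus has $\gg|P'|/(\delta m_1^2)$ elements. Thinning it by a constant factor, we obtain a set $P''$ with
\[
|P''|\gg|P'|/(\delta m_1^2)
\]
whose lines satisfy the hypothesis on $\mathcal L$ in Theorem \ref{WW}.

For $p\in P''$ let $Y(\ell_p)$ be the union of the $\delta$-discs centred at the points of $\ell_p$ with abscissa in $B_p$. Then $|Y(\ell_p)|\asymp\theta m_2\delta^2$, so we may take $\lambda\asymp\delta\theta m_2$. Fix a small $\epsilon>0$, and let $\epsilon_1\geq2\epsilon$ be the least multiple of $\epsilon$ with $\delta^{\epsilon_1}\leq\theta^2\delta^{2\epsilon}$. Then $\delta^{\epsilon_1}\gg\theta^2\delta^{3\epsilon}$. Since $\theta^2\gg\Gamma\geq\delta^{1/4}$, we have $\epsilon_1<1/2$, so only $O_\epsilon(1)$ values of $\epsilon_1$ can occur. The $\delta$-neighbourhood of a segment of length $\delta^{\epsilon_1}$ meets $\ll m_2\delta^{\epsilon_1/2}\leq\theta m_2\delta^{\epsilon}$ of the discs. Theorem \ref{WW} applies with $\epsilon_2=\epsilon$, and gives
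\begin{equation}\label{lower}
\Big|\bigcup_{p\in P''}Y(\ell_p)\Big|\gg_\epsilon\delta^{3\epsilon}\,\theta\,(\delta\theta m_2)^{1/2}\cdot\frac{\theta m_2\delta^2|P'|}{\delta m_1^2}
=\delta^{2+3\epsilon}\,\frac{\theta^{3/2}}{m_1\Gamma}\cdot\theta m_2|P'| .
\end{equation}

On the other hand, let $s\in B_p$, and let $(s,z)$ be the corresponding element of $\mathcal S$. The point of $\ell_p$ with abscissa $s$ has ordinate $\Delta/f_s(p)$. As $|f_s(p)|\asymp\Delta\geq\delta^{1/4}$, this ordinate is $\Delta/z+O(\delta/\Delta)$. Each disc therefore lies in a rectangle of area $O(\delta^2/\Delta)$ that depends only on $(s,z)$. The left side of \eqref{lower} is thus $O(|\mathcal S|\delta^2/\Delta)$. Together with \eqref{pigeon}, this proves \eqref{claim}.
\end{proof}

\section{Proof of main proposition}\label{sec:proof}

We now combine Lemma \ref{separated} and Proposition \ref{energy}.

\begin{proof}[Proof of Proposition \ref{bilinear}]
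Partition $\R$ into intervals of length $U^{1/2}$, which we call cells. Splitting $X$ and $Y$ into $O(\log U)$ subsets, we may assume that each cell meeting $X$ contains between $\nu_1$ and $2\nu_1$ of its points, and that each cell meeting $Y$ contains between $\nu_2$ and $2\nu_2$ of its points. Note that $\nu_1,\nu_2\leq KU^{1/4}$. Replacing $(X,Y)$ by $(-Y,-X)$ if necessary, we may assume that $\nu_1\leq\nu_2$. After a common translation, $Y\subset[0,U/100]$. The cells are reflected and translated along with the sets.

Put $\delta=U^{-1/2}$. Let $UA$ and $UB$ be the sets of midpoints of the cells meeting $X$ and $Y$ respectively. Then $A$ and $B$ satisfy the hypotheses of Proposition \ref{energy} with
\[
m_i=2KU^{1/2}/\nu_i,\qquad\Gamma^2=2K\nu_2/\nu_1^2 .
\]

\emph{First bound.} The set $X$ is a disjoint union of $O(\nu_1)$ sets that are $U^{1/2}$-separated, each with $O(m_1)$ elements. The same holds for $Y$, with $\nu_2$ and $m_2$. By Lemma \ref{separated},
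\begin{equation}\label{first}
|\mathcal B|\lessapprox\nu_1\nu_2U^{3/16}(m_1m_2)^{3/4}\ll K^{3/2}U^{15/16}\nu_2^{1/2}.
\end{equation}

\emph{Second bound.} Let $s_0\in UB$, and write the points of $Y$ in its cell as $s=s_0+y$. Taylor's formula gives
\[
\varphi(t-s)=\varphi(t-s_0)-y-y\log(t-s_0)+R\Big(\frac{t-s_0}U,\delta y\Big),\qquad R(v,z)=z^2\int_0^1\frac{(1-a)\,da}{v-a\delta z}.
\]
The function $R$ has uniformly bounded derivatives near $[1/5,5]\times[-1/2,1/2]$. We may therefore insert a smooth cutoff and separate the variables in $e^{iR}$ by Fourier inversion, at the cost of a constant factor. The contribution of the cell to $\mathcal B$ is then $\ll\sum_y|F_{s_0}(y)|$, where
\[
F_{s_0}(y)=\sum_{t\in X}\alpha_{t,s_0}(t-s_0)^{-iy}
\]
for certain coefficients with $|\alpha_{t,s_0}|\leq1$. Lemma \ref{sampling}, applied to $F_{s_0}^2$ with $\rho=U^{1/2}$, gives
\[
\sum_y|F_{s_0}(y)|^4\ll U^{1/2}\,\Big|\Big\{(t_i)\in X^4:\ \Big|\log\frac{(t_1-s_0)(t_2-s_0)}{(t_3-s_0)(t_4-s_0)}\Big|\leq4\pi\delta\Big\}\Big| .
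\]
Moving each $t_i$ to the midpoint of its cell changes the logarithm by $O(\delta)$. By H\"older's inequality and Proposition \ref{energy},
\begin{align*}
|\mathcal B|^4&\ll|Y|^3U^{1/2}\nu_1^4E(A,B)
\lessapprox K^3U^2\nu_1^4\cdot\frac{K^4U^2}{\nu_1^3\nu_2}\Big(\frac{K\nu_2}{\nu_1^2}\Big)^{1/4}
=K^{29/4}U^4\nu_1^{1/2}\nu_2^{-3/4}.
\end{align*}
Since $\nu_1\leq\nu_2$, it follows that
\begin{equation}\label{second}
|\mathcal B|\lessapprox K^{29/16}U\nu_2^{-1/16}.
\end{equation}

Raise \eqref{first} to the power $1/9$ and \eqref{second} to the power $8/9$, and multiply. The powers of $\nu_2$ cancel, leaving $|\mathcal B|\lessapprox K^{16/9}U^{143/144}$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Counterexamples for varying moduli}

In this section we prove Theorem \ref{counter}. Implied constants may depend on $\sigma$ and $d$.

\begin{lemma}\label{gauss}
Let $q$ be prime, let $\chi$ be a nonprincipal character modulo $q$, and let $q\nmid b$. Let $I$ be a set of $H$ consecutive integers, where $H/(q\log q)$ is sufficiently large. If $\vartheta:I\to\R$ has total variation at most $1/100$, then
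\[
\Big|\sum_{n\in I}\chi(n)\,e\Big(-\frac{bn}q+\vartheta(n)\Big)\Big|\geq\frac H{2q^{1/2}} .
\]
\end{lemma}

\begin{proof}
Write $\chi(n)=\tau(\overline\chi)^{-1}\sum_{a\bmod q}\overline\chi(a)e(an/q)$, where the Gauss sum $\tau(\overline\chi)$ has modulus $q^{1/2}$. The term $a\equiv b$ contributes at least $0.9Hq^{-1/2}$ in modulus. By partial summation the other terms contribute $O(q^{1/2}\log q)$ in total.
\end{proof}

\subsection{Proof of Theorem \ref{counter}(a)}
Let $Q=N^{2-2\sigma}/10$. Consider the intervals
\[
|\alpha-b/q|\leq\frac1{100N},\qquad Q/2<q\leq Q\ \text{prime},\quad1\leq b<q .
\]
They lie in $[0,1]$ and have total length $\gg Q^2/(N\log N)$. Those with the same $q$ are disjoint. Hence some $\alpha$ lies in an interval belonging to $q$ for $\gg Q^2/(N\log N)$ different primes $q$.

For such a prime, apply Lemma \ref{gauss} with $\vartheta(n)=(b/q-\alpha)n$. Each of the $q-2$ primitive characters modulo $q$ satisfies
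\[
|D(0,\chi)|\geq\frac{N-1}{2Q^{1/2}}\geq N^\sigma .
\]
Altogether there are $\gg Q^3/(N\log N)\gg N^{5-6\sigma}/\log N$ such characters. \qed

\subsection{Proof of Theorem \ref{counter}(b)}
Fix $\beta\in(0,1)$, to be chosen at the end in terms of $\sigma$ and $d$, and let $R$ be a large integer. By the prime number theorem and averaging, there is an integer $P\asymp R^{1/\beta}$ such that $P-u$ is prime for $\gg R/\log R$ integers $u\in[R/2,R]$. With a small constant $c_1>0$, put
\[
J=P^{2d},\qquad H=\lfloor c_1JP^2/R\rfloor,\qquad N=JH\asymp P^{4d+2}/R .
\]

\emph{The coefficients.} Separating the even and odd digits in base $P$, we write each $0\leq j<J$ uniquely as
\[
j=f_j+Pg_j,\qquad f_j=\sum_{i=0}^{d-1}x_iP^{2i},\quad g_j=\sum_{i=0}^{d-1}y_iP^{2i},\quad0\leq x_i,y_i<P .
\]
Put $n_j=N+jH$ and $\xi_j=(N/P+Hg_j)/n_j$. For signs $\varepsilon_j$ to be chosen, let
\[
a_n=\varepsilon_j\,e(-\xi_jn)\qquad(n_j<n\leq n_j+H).
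\]
Then $D(t,\chi)=\sum_j\varepsilon_jS_j(t,\chi)$, where the sums $S_j$ do not depend on the signs.

\emph{Small projections.} Fix $u\in[R/2,R]$ with $q=P-u$ prime. The integer
\[
v_j=j-qg_j=f_j+ug_j
\]
has digits $x_i+uy_i<(u+1)P\leq P^2$ in base $P^2$. So $v_j$ takes $O((PR)^d)$ values, each for $O((P/R)^d)$ indices $j$. As there are $P^{2d}$ indices, there is a set $\mathcal V_q$ of $\gg(PR)^d$ values, each of which is taken $\gg(P/R)^d$ times. For $v\in\mathcal V_q$ put
\[
t_v=2\pi\Big(\frac NP-\frac Nq-\frac{Hv}q\Big).
\]
Since $v\ll RJ/P$, we have $t_v\ll NR/P^2\leq c_1J^2$. The definition of $\xi_j$ gives
\begin{equation}\label{resonance}
2\pi n_j(\xi_j-1/q)=t_v\qquad\text{whenever }v_j=v .
\end{equation}

\emph{The large values.} Let $W_0$ be the set of pairs $(t,\chi)$ where $q$ is one of the primes above, $\chi$ is primitive modulo $q$, and $t$ is an integer with $|t-t_v|\leq c_1J$ for some $v\in\mathcal V_q$. For a given $q$ these ranges of $t$ are disjoint, because $H/q\asymp JP/R$. For large $R$ the set $W_0$ is $(N^{1/(4d+1)},N)$-spaced, and
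\begin{equation}\label{size}
|W_0|\gg\frac R{\log R}\cdot P\cdot(PR)^d\cdot J\asymp\frac R{\log R}\cdot\frac N{(P/R)^{d+1}} .
\end{equation}

Let $(t,\chi)\in W_0$ correspond to $q$ and $v$, and suppose that $v_j=v$. Then
\[
S_j(t,\chi)=\sum_{n_j<n\leq n_j+H}\chi(n)\,e\Big(-\frac nq+\vartheta(n)\Big),\qquad\vartheta(x)=\frac t{2\pi}\log x-\Big(\xi_j-\frac1q\Big)x .
\]
By \eqref{resonance}, $2\pi\vartheta'(x)=t/x-t_v/n_j$. The variation of $\vartheta$ over the range of summation is therefore
\[
\ll\frac{H|t-t_v|}N+\frac{H^2|t_v|}{N^2}\ll c_1,
\]
with an implied constant independent of $c_1$. If $c_1$ is small enough, Lemma \ref{gauss} gives $|S_j(t,\chi)|\gg HP^{-1/2}$. Summing over these $j$,
\[
\sum_j|S_j(t,\chi)|^2\gg(P/R)^dH^2/P\asymp N(P/R)^{d+1}.
\]

Now choose the signs independently and uniformly at random. Then $\mathbb E|D|^2=\sum_j|S_j|^2$ and $\mathbb E|D|^4\leq3(\mathbb E|D|^2)^2$. By the Paley--Zygmund inequality, $|D(t,\chi)|^2\geq\frac12\sum_j|S_j(t,\chi)|^2$ with probability at least $1/12$. Hence for some choice of signs there is a set $W\subset W_0$ with $|W|\geq|W_0|/12$ on which $|D|^2\gg N(P/R)^{d+1}$.

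\emph{Conclusion.} Define $\sigma(\beta)$ by
\[
2\sigma(\beta)-1=\frac{(d+1)(1-\beta)}{4d+2-\beta}.
\]
In view of \eqref{size}, we have shown that
\[
|D(t,\chi)|\gg N^{\sigma(\beta)}\ \text{ on }W,\qquad|W|\gg\frac{N^{2-2\sigma(\beta)+\beta/(4d+2-\beta)}}{\log N}.
\]
As $\beta$ increases from $0$ to $1$, $\sigma(\beta)$ decreases continuously from $\frac58+\frac1{16d+8}$ to $\frac12$. So $\sigma=\sigma(\beta_0)$ for some $\beta_0\in(0,1)$. Taking $\beta$ slightly smaller than $\beta_0$ proves the theorem with $\kappa=\beta_0/(8d+4)$. \qed

\begin{remark}
We have not tried to optimise the exponent $0.746$. The proof of Theorem \ref{main} tolerates losses of size $N^{O(c)}$ away from the diagonal, and this is why it allows characters of small conductor. Theorem \ref{counter}(b) shows that no argument which allows such characters can reach $\sigma=5/8$. A proof of Montgomery's conjecture in the range $1/2<\sigma\leq5/8$ would have to break down under twists of conductor $N^{\epsilon}$.
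\end{remark}

\end{document}
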